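\documentclass[aps,prl,onecolumn]{revtex4-2}
\usepackage{amsmath,amssymb}
\begin{document}

\title{Rigorous bounds on the sublattice magnetizations of the spin-$s$ quantum Heisenberg antiferromagnets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We turn the random-phase magnon theory of the spin-$s$ Heisenberg antiferromagnet into a set of exact inequalities. In three or more dimensions, the true sublattice magnetization $M$ and the random-phase value $M_R$ obey $M^2\geq M_R^2-1$ for every spin, at all temperatures below the random-phase N\'eel point. A complementary upper bound shows that $M-M_R=O(1/s)$ at temperatures up to the order of the magnon bandwidth. The key step is a proof that the on-site magnon number has a log-concave distribution.
\end{abstract}
\maketitle

The quantum Heisenberg antiferromagnet describes many magnetic insulators, from the spin-$\frac12$ cuprates to the high-spin manganese compounds. Its order parameter is the sublattice magnetization $M(T)$. Spin-wave theory predicts $M$ at low temperature \cite{anderson,kubo}, while simulations and series locate the N\'eel temperature $T_N$ \cite{numerics}. The standard formula for the whole ordered phase is the random-phase approximation (RPA) \cite{rpa,callen}. Liu \cite{liu} derived it for any spin $s$ from a magnon Hamiltonian that excludes states with more than $2s$ magnons on a site. He obtained a magnetization $M_R(T)$, a N\'eel temperature $T_R$, and all on-site multimagnon correlations. The derivation decouples operators on neighboring sites, and the error of that step is not estimated.

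Rigorous work has concentrated on the existence of order. Infrared bounds \cite{fss} were applied to antiferromagnets by Dyson, Lieb, and Simon \cite{dls} and sharpened by Kennedy, Lieb, and Shastry \cite{kls}; see also Ref.~\cite{bu}. The theorem of Koma and Tasaki \cite{kt} converts these results into lower bounds on $M$. A computer-assisted refinement has recently settled the ground state of the spin-$\frac12$ square lattice \cite{bootstrap}. These arguments use the zero-field state and treat the three spin components alike, although only two are soft in the ordered phase. Their bounds on $M$ therefore miss even the first spin-wave correction. Spin-wave theory has been justified for ferromagnets \cite{ferro}, but we know of no corresponding theorem for $M(T)$ in the antiferromagnet.

In this Letter we prove that on the hypercubic lattice in $d\geq3$ dimensions, for every $s$ and all $0\leq T<T_R$,
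\begin{equation}\label{main}
-1\;\leq\; M(T)^2-M_R(T)^2\;\leq\;(1+\eta)\left(\psi+\tfrac12\right)^2 .
\end{equation}
Here $\psi$ is the RPA magnon number and $\eta<1.52$ is a lattice constant, both defined below. Since $M_R^2$ is of order $s^2$, the RPA curve is a lower bound up to a correction of relative order $1/s^2$, and the correction to $M^2$ stays bounded all the way to $T_R$. The two sides together establish Kubo's finite-temperature spin-wave formula at large spin. We also show that the multimagnon correlations of Ref.~\cite{liu}, evaluated at the true magnetization, are exact upper bounds.

We take a periodic box of even side with $N$ sites and put $Z=2d$, $X=s(s+1)$, and $\beta=1/T$. The model is $J\sum_{\langle ij\rangle}\mathbf S_i\cdot\mathbf S_j$, with $J>0$, in a staggered field $h>0$. Rotating one sublattice by $\pi$ about the $y$ axis gives
\begin{equation}\label{H}
H=-J\sum_{\langle ij\rangle}\left(S^x_iS^x_j-S^y_iS^y_j+S^z_iS^z_j\right)-h\sum_iS^z_i .
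\end{equation}
This operator is real, has the symmetries of the lattice, and commutes with $\sum_i(-1)^iS^z_i$. For neighbors $i,j$ we define
\begin{equation}
m=\langle S^z_i\rangle,\qquad
2q=2\langle (S^x_i)^2\rangle=X-\langle (S^z_i)^2\rangle,\qquad
c=\langle S^x_iS^x_j\rangle=-\langle S^y_iS^y_j\rangle,\qquad
E=c+\langle S^z_iS^z_j\rangle .
\end{equation}
We have $c\geq0$, because $e^{-\beta H}$ has nonnegative matrix elements.

By definition, $-M$ is the right derivative at $h=0$ of the infinite-volume free energy per site, and $T_N=\sup\{T:M>0\}$. By ``the limit'' we mean $N\to\infty$ followed by $h\downarrow0$, along subsequences on which the quantities considered converge. At $T=0$ we let $\beta\to\infty$ first. Concavity of the free energy gives $m\to M$ in the limit.

Let $\int_k$ be the average over the Brillouin zone, and put
\begin{equation}
r_k=\frac1d\sum_{\mu=1}^d\cos k_\mu,\qquad \epsilon_k=\sqrt{1-r_k^2},\qquad
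\xi=\int_k\frac1{\epsilon_k},\qquad \eta=\int_k\frac1{\epsilon_k^2},\qquad \zeta=\int_k\epsilon_k .
\end{equation}
For $d=3$ the known values are $\xi=1.15672$, $\eta=1.51639$, and $\zeta=0.90284$ \cite{constants}. In higher dimensions $\xi$ and $\eta$ are smaller and $\zeta$ is larger. This follows from Jensen's inequality, since $r_k$ is the average of its versions with one direction omitted.

In the RPA the magnon number $n=s-S^z_i$ has the truncated geometric distribution $P_\psi(n)\propto[\psi/(1+\psi)]^n$, $0\leq n\leq2s$ \cite{callen}. Its magnetization is
\begin{equation}\label{mpsi}
m_\psi=s-\psi+\frac{(2s+1)\psi^{2s+1}}{(1+\psi)^{2s+1}-\psi^{2s+1}} .
\end{equation}
With $b=\beta JZ/2$, the equations of Ref.~\cite{liu} are
\begin{equation}\label{rpa}
M_R=m_\psi,\qquad 1+2\psi=\int_k\frac{\coth(bM_R\epsilon_k)}{\epsilon_k},\qquad T_R=\frac{JZX}{3\eta}.
\end{equation}

It is convenient to use the squared magnetization as the variable. Let $Q(y)$ be the value of $X-\langle(S^z)^2\rangle$ in the distribution $P_\psi$ with $m_\psi^2=y$. Then $Q(0)=2X/3$ and $Q\geq s$. In this distribution $(1+\psi)\langle S^-S^+\rangle=\psi\langle S^+S^-\rangle$, so $Q(y)=\sqrt y\,(1+2\psi)$. We also define
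\begin{equation}\label{FG}
u_k(y)=\frac{\sqrt y}{\epsilon_k}\coth(b\sqrt y\,\epsilon_k),\qquad
F(y)=\int_ku_k(y),\qquad G(y)=\int_kr_k^2\,u_k(y).
\end{equation}
The RPA then reads $Q(R)=F(R)$, with $R=M_R^2$.

We can write $u_k=\varphi(b^2y\epsilon_k^2)/(b\epsilon_k^2)$, where
\[
\varphi(t)=\sqrt t\coth\sqrt t=1+\sum_{l\geq1}\frac{2t}{t+\pi^2l^2}.
\]
This function is increasing and concave, and $\varphi\leq1+t/3$. Also $2\varphi\varphi'\leq1$, because $\varphi^2-t=t/\sinh^2\!\sqrt t$ decreases. Hence $F$ and $G$ are increasing and concave. Since $\epsilon_k^2u_k$ increases with $\epsilon_k$, Chebyshev's integral inequality gives
\begin{equation}\label{cheb}
F\leq\eta\int_k\epsilon_k^2u_k=\eta\,(F-G).
\end{equation}

We need one more property of the RPA functions,
\begin{equation}\label{slope}
Q'(y)\leq-a,\qquad a=\frac{4X-3}{10X}.
\end{equation}
For $s=\frac12$, $Q$ is constant and $a=0$. For $s=1$, $Q=(2+\sqrt{4-3y})/3$ and $a=\frac14$. For $s\geq\frac32$ we have $0.32\leq a<0.4$, and we argue as follows.

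Put $1+2\psi=\coth(\alpha/2)$. Then $m_\psi$ is the Brillouin function of $\alpha$, which is concave for $\alpha>0$. Its derivative is the variance $v=X-Q-y$ of $S^z$. Concavity and Eq.~(\ref{mpsi}) give, for every spin,
\begin{equation}\label{v}
v\leq X/3,\qquad v\leq m_\psi/\alpha\leq Q/2,\qquad v\leq\psi(1+\psi).
\end{equation}
Differentiating $Q=m_\psi\coth(\alpha/2)$, we find
\[
Q'=-a-\frac{W}{4yv},\qquad W=Q^2-y-2v(Q+2ay).
\]
A second differentiation, using $1+2aX=\frac43(1-a)X$, yields
\[
W'=2(1-a)\left(Q-\tfrac23X\right)+2a(3-2a)y-\frac{4Q+4ay-2v}{4yv}\,W .
\]
By Eq.~(\ref{v}), $Q-\frac23X\geq-y$. The first two terms therefore add up to at least $2y(4a-2a^2-1)>0$. The coefficient of $-W$ is positive because $v\leq Q/2$. Thus $W'>0$ wherever $W\leq0$ and $y>0$. As $W(0)=0$, the function $W$ is never negative, which proves Eq.~(\ref{slope}). In particular, the RPA has exactly one solution $R>0$ for $T<T_R$.

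We now turn to the exact model, and first determine the shape of the true on-site distribution. The tool is the quantum Lee--Yang theorem of Asano and of Suzuki and Fisher \cite{asf}, recently developed as a theory of Lee--Yang tensors \cite{wong}. We use it with the Lee--Yang axis perpendicular to the field, where it becomes a half-plane property \cite{cosw}. For completeness we prove this version.

Represent each spin as the symmetric subspace of $2s$ qubits, with $0$ meaning up. To an operator $K$ on qubits associate the polynomial $\sum_{\sigma,\sigma'}K_{\sigma\sigma'}z^\sigma w^{\sigma'}$, which has one row variable $z$ and one column variable $w$ per qubit. Call a polynomial stable if it vanishes identically or has no zero at which all variables have positive real part. By the Gauss--Lucas and Hurwitz theorems, stability is preserved by differentiation, by setting a variable to zero, and by limits \cite{cosw}.

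Stability is also preserved by contracting a row index with a column index. Indeed, if $K_0+K_1z+K_2w+K_3zw$ is stable, the substitution $w=1/z$ shows that $K_1z^2+(K_0+K_3)z+K_2$ is stable. Differentiating at $z=0$ leaves $K_0+K_3$. Hence tensor products, products, and partial traces of stable operators are stable.

By the Trotter formula, the Gibbs operator is built from three kinds of factors.

(i) A field factor has a polynomial proportional to $1+\kappa zw$ with $\kappa>0$. It is stable because $zw$ is never a negative number.

(ii) The projector onto the symmetric subspace of a site has a polynomial that is symmetric in the $z$'s and in the $w$'s. It equals $(1+zw)^{2s}$ when each set of variables coincides. It is stable by the Grace--Walsh--Szeg\H{o} theorem, which says that a symmetric multiaffine polynomial takes every one of its values on a product of equal half-planes at a point where all variables coincide.

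(iii) A bond factor between two qubits is proportional to $1+2\kappa|\Phi\rangle\langle\Phi|$, with $\kappa>0$ and $|\Phi\rangle=(|00\rangle+|11\rangle)/\sqrt2$. Its polynomial is
\[
(1+z_1w_1)(1+z_2w_2)+\kappa(1+z_1z_2)(1+w_1w_2).
\]
The quotient of the two products is the cross ratio of the pair $z_1,w_2$, in the right half-plane, and the pair $-1/w_1,-1/z_2$, in the left half-plane. A cross ratio is negative only if the two pairs interlace on a circle or line. That is impossible here, because a circle or line meets a half-plane in a connected set.

It follows that every reduced density matrix of the Gibbs state is stable, and it is nonzero because its trace is one.

Apply this to one site. Its density matrix is diagonal in $n$, with entries $P(n)>0$. Setting all variables equal to $z$ gives $\sum_n\binom{2s}nP(n)z^{2n}$, and $z^2$ covers the plane cut along the negative axis. Therefore
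\begin{equation}\label{real}
\sum_{n=0}^{2s}\binom{2s}{n}P(n)\,t^n\quad\text{has only real zeros, and}\quad P(n)^2\geq P(n-1)P(n+1).
\end{equation}
The second statement follows from the first by Newton's inequalities. The RPA is the extreme case in which all zeros coincide.

Choose $\psi$ so that $m_\psi=m$. Since $\ln(P/P_\psi)$ is concave, the set where $P\geq P_\psi$ is an interval. Given a convex function $\Gamma(n)$, take an affine function $\ell$ with $\Gamma\leq\ell$ on that interval and $\Gamma\geq\ell$ outside it. The two distributions have the same mean, so
\[
\sum_n\Gamma\,(P-P_\psi)=\sum_n(\Gamma-\ell)(P-P_\psi)\leq0 .
\]
This is the standard cut argument \cite{karlin}. The choice $\Gamma=\binom nl$ bounds the multimagnon correlations by the expressions of Ref.~\cite{liu}:
\begin{equation}\label{pn}
p_l=\Big\langle\binom nl\Big\rangle\leq\frac{\psi^l}{(1+\psi)^{2s+1}-\psi^{2s+1}}\sum_{j=0}^{2s-l}\binom{2s+1}{j}\psi^j,\qquad 1\leq l\leq 2s .
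\end{equation}
The choice $\Gamma=(s-n)^2$ gives, in the limit,
\begin{equation}\label{one}
2q\geq Q(M^2).
\end{equation}

Next take one qubit from each of two neighboring sites, and write $c_z=\langle S^z_iS^z_j\rangle$. By symmetry, their density matrix has the diagonal entries
\[
\rho_{00},\rho_{11}=\frac{s^2\pm2sm+c_z}{4s^2},\qquad \rho_{01}=\rho_{10}=\frac{s^2-c_z}{4s^2},
\]
and one off-diagonal pair $\langle00|\rho|11\rangle=\langle11|\rho|00\rangle=g=c/(2s^2)$. With all variables equal, its polynomial is $\rho_{00}+2(\rho_{01}+g)z^2+\rho_{11}z^4$. The roots in $z^2$ must be real, so $\rho_{00}\rho_{11}\leq(\rho_{01}+g)^2$. This simplifies to $(c_z-c)(s^2+c)\leq m^2s^2$. In the limit,
\begin{equation}\label{two}
E\leq2c+\frac{s^2M^2}{s^2+c}\leq 2c+M^2 .
\end{equation}

It remains to control the transverse fluctuations, for which we combine known methods. Gaussian domination \cite{dls,bu} states that, for real numbers $\lambda_i$, the partition function does not increase when
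\[
-J\sum_{\langle ij\rangle}(S^x_i-S^x_j)(\lambda_i-\lambda_j)+\frac J2\sum_{\langle ij\rangle}(\lambda_i-\lambda_j)^2
\]
is added to $H$. Its proof uses the reality of $S^x$, $iS^y$, and $S^z$, and it allows any real one-site term that is the same on all sites. It therefore applies at $h>0$, as in Ref.~\cite{broken}.

Let $A_k$ and $B_k$ be the Fourier transforms of $S^x_i$ and $S^y_i$, normalized by $N^{-1/2}$. For an operator $A$, let $\chi(A)$ be its static susceptibility and $f(A)=\langle[A^\dagger,[H,A]]\rangle$. Gaussian domination at second order in $\lambda$, and a direct evaluation of the commutator, give
\begin{equation}\label{ir}
\chi(A_k)\leq\frac1{JZ(1-r_k)},\qquad f(A_k)=JZE(1+r_k)+hm .
\end{equation}
A staggered rotation by $\pi/2$ about the $z$ axis leaves $H$ invariant and maps $B_k$ to $\pm A_{k+(\pi,\dots,\pi)}$. Hence $B_k$ obeys Eq.~(\ref{ir}) with $r_k$ replaced by $-r_k$. Moreover, $[H,B_0]=ihA_0$ implies $\chi(A_0)=f(B_0)/h^2=m/h$.

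For eigenstates $l,l'$ of $H$ with Boltzmann probabilities $\varrho_l,\varrho_{l'}$ and energy difference $\omega=E_{l'}-E_l$, place the weight $|\langle l'|A|l\rangle|^2(\varrho_l-\varrho_{l'})/\omega$ at $\omega$. (The quotient means $\beta\varrho_l$ when $\omega=0$.) This defines a positive measure $\nu_A$ with mass $\chi(A)$ and second moment $f(A)$. The structure factor $\mathcal S_k=\frac12\langle A_k^\dagger A_k+A_kA_k^\dagger\rangle$ satisfies
\begin{equation}\label{spec}
2\mathcal S_k=\int\omega\coth\frac{\beta\omega}2\,d\nu_{A_k},\qquad
m^2\leq2\mathcal S_k\int\omega\tanh\frac{\beta\omega}2\,d\nu_{B_k}.
\end{equation}
The second relation is the Schwarz inequality applied to $\langle[A_k^\dagger,B_k]\rangle=im$. Both integrands are nonnegative concave functions $\Theta(\omega^2)$, as their partial fractions show. By Jensen's inequality each integral is at most $\chi\,\Theta(f/\chi)$, and this expression increases with $\chi$. We may therefore insert Eq.~(\ref{ir}).

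At fixed $h>0$, $\mathcal S_0$ is bounded in $N$, so there is no transverse condensate. For $k\neq0$, $\mathcal S_k\leq\mathrm{const}/(1-r_k)$ uniformly in $N$ and $h\leq J$, and this bound is integrable. In the limit we obtain a function $\mathcal S_k$ with $q=\int_k\mathcal S_k$, $c=\int_kr_k\mathcal S_k$, and
\begin{equation}\label{sandwich}
\frac{M^2}{E}\,(1+r_k)\,u_k(E)\;\leq\;2\mathcal S_k\;\leq\;(1+r_k)\,u_k(E).
\end{equation}
The upper bound is of the Falk--Bruch type \cite{fb,dls}. The lower bound, used only when $M>0$, follows the ideas of Roepstorff and of Pitaevskii and Stringari \cite{ps}. Together they force $E\geq M^2$, and the RPA amounts to setting $E=M^2$.

We integrate the upper bound with the nonnegative weights $1$ and $1+r_k$. Terms odd in $r_k$ drop out. Combining the result with Eq.~(\ref{one}), we obtain
\begin{equation}\label{three}
Q(M^2)\leq F(E),\qquad Q(M^2)+2c\leq F(E)+G(E).
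\end{equation}
Equations (\ref{two}) and (\ref{three}) are the exact replacement for the RPA equation. They hold for every spin and temperature.

We now prove the lower bound in Eq.~(\ref{main}). For $s=\frac12$ it is trivial, so let $s\geq1$ and suppose $D=R-M^2>0$. Put $U=E-R$, and let $G$, $F'$, and $G'$ denote values at $y=R$. By Eq.~(\ref{slope}), $Q(M^2)\geq F(R)+aD$. Equation (\ref{three}), concavity, and the inequality $U+D\leq2c$ from Eq.~(\ref{two}) then give
\begin{equation}\label{lin}
aD\leq F'U,\qquad (1-F'-G')\,U+(1+a)D\leq G .
\end{equation}
In particular $U>0$.

To estimate the coefficients, put $u_*=\sqrt R\coth(b\sqrt R)$. The properties of $\varphi$ give, at $y=R$,
\[
\frac{u_*}{\epsilon_k}\leq u_k\leq\frac{u_*}{\epsilon_k^2},\qquad
u_k'\leq\frac1{2\epsilon_k^2u_k}\leq\frac1{2\epsilon_ku_*}.
\]
Integration over $k$ yields
\begin{equation}\label{coef}
Q(R)\leq\eta u_*,\qquad G\leq(\eta-1)u_*,\qquad F'\leq\frac{\xi}{2u_*},\qquad F'+G'\leq\frac{2\xi-\zeta}{2u_*}<\frac{0.71}{u_*}.
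\end{equation}
For $s\geq\frac32$ we have $u_*\geq s/\eta>0.98$. For $s=1$, either $u_*\geq\sqrt R\geq0.71$, or else $Q(R)>1.19$ and $u_*>0.78$. Thus $F'+G'<1$ in every case.

We may now eliminate $U$ from Eq.~(\ref{lin}), which gives $[a(1-G')+F']D\leq F'G$. The bracket is at least $a$, since $G'\leq F'$ and $a<1$. So $aD\leq F'G\leq\xi(\eta-1)/2$. Equations (\ref{lin}) and (\ref{cheb}) also give $(1+a)D\leq G\leq(1-1/\eta)\,2X/3$. We conclude that
\begin{equation}\label{lower}
M^2\geq M_R^2-C,\qquad C=\min\left\{\frac{\xi(\eta-1)}{2a},\ \frac{2X(\eta-1)}{3\eta(1+a)}\right\}.
\end{equation}
The constant is below $0.37$ for $s=1$ and below $0.94$ for all $s\geq\frac32$.

For the upper bound, let $s$ be arbitrary, let $\psi$ be the solution of Eq.~(\ref{rpa}), and suppose $M^2>R$. We have $M^2\leq X-2q$ and $R=X-Q(R)-v$. Equation (\ref{v}) then gives
\begin{equation}\label{up1}
M^2-R\leq\psi(1+\psi)+Q(R)-2q .
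\end{equation}
If $2q\geq Q(R)$ we are done. Otherwise $q<M_R(\psi+\frac12)$. Put $Y=M^2F(E)/E$. The lower bound in Eq.~(\ref{sandwich}), integrated with the weights $1$ and $1-r_k$, gives $2q\geq Y$ and, by Eq.~(\ref{cheb}), $2q-2c\geq Y/\eta$. Since $E\geq M^2>R$, we also have $Q(R)=F(R)\leq F(E)$. Using Eq.~(\ref{two}),
\[
Q(R)-2q\leq F(E)-Y=\frac{Y(E-M^2)}{M^2}\leq\frac{Y(2q-Y/\eta)}{M^2}\leq\frac{\eta q^2}{M^2}\leq\eta\left(\psi+\tfrac12\right)^2 .
\]
Inserting this into Eq.~(\ref{up1}) completes the proof of Eq.~(\ref{main}).

At low temperature the two bounds close in on each other. From Eq.~(\ref{v}) and $\coth t\leq1+1/t$,
\[
\tfrac23X-R\leq Q(R)=F(R)\leq\xi M_R+\tfrac23X\,T/T_R .
\]
For $T\leq T_R/2$ this implies $M_R\geq s/4$. With $\theta=T/(Js)$, it follows that $1+2\psi\leq\xi+8\eta\theta/Z$. Equation (\ref{main}) therefore gives
\begin{equation}\label{acc}
|M-M_R|\leq\mathrm{const}\,\frac{(1+\theta)^2}{s},\qquad 0\leq T\leq T_R/2,
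\end{equation}
with an absolute constant.

Now let $s\to\infty$ with $\theta$ bounded. Then $\psi$ is bounded, and the last term of Eq.~(\ref{mpsi}) is exponentially small. Equation (\ref{rpa}) says that $\psi=\psi_{\rm sw}(\theta s/M_R)$, where $\psi_{\rm sw}$ is the Lipschitz function defined in the next equation. Hence, uniformly for bounded $\theta$,
\begin{equation}\label{sw}
M=s-\psi_{\rm sw}(\theta)+O(1/s),\qquad
\psi_{\rm sw}(\theta)=\frac12\int_k\left[\frac1{\epsilon_k}\coth\frac{Z\epsilon_k}{2\theta}-1\right].
\end{equation}
This is the formula of Anderson and Kubo \cite{anderson,kubo}. In three dimensions, expanding about the two zeros of $\epsilon_k$ gives
\[
M(0)-M(T)=\frac{\sqrt3}{72}\,\theta^2+O(\theta^4)+O(1/s).
\]
The $T^2$ law and its coefficient are thus established for $J\sqrt s\ll T\ll Js$.

The N\'eel temperature is bounded most simply by using Eq.~(\ref{three}) as a pair of sum rules, in the manner of Ref.~\cite{kls}. Suppose $M=0$, so that $E\leq2c$, and put $\Delta=2X/3-\eta/b=2\eta(T_R-T)/(JZ)$. With $\varphi\leq1+t/3$ and $\int_kr_k^2=1/Z$, Eq.~(\ref{three}) becomes
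\[
\Delta\leq\frac{2bc}3,\qquad \Delta+\left[2-\frac{2b}3\Big(1+\frac1Z\Big)\right]c\leq\frac{\eta-1}b .
\]
The bracket is nonnegative for $T\geq(Z+1)J/6$. Eliminating $c$ then gives $\Delta(3-b/Z)\leq\eta-1$. Consequently
\begin{equation}\label{TN}
M(T)>0\quad\text{if}\quad \frac{(Z+1)J}6\leq T<T_R-\frac{JZ(1-1/\eta)}{6-J/T}.
\end{equation}
On the simple cubic lattice this yields $T_N\geq T_R-0.372J$ for all $s\geq1$. The criterion of Ref.~\cite{dls} gives $T_R-J$ asymptotically at large $s$.

Table~\ref{tab} lists explicit values for the simple cubic lattice. At $T=0$ we have $F(E)=\xi\sqrt E$ and $G(E)=(\xi-\zeta)\sqrt E$, and the first inequality in Eq.~(\ref{two}) improves on Eq.~(\ref{lower}). For a trial value $m_0$, put $e_0=m_0[1+2(s-m_0)]/\xi$ and $c_0=(\xi-\zeta)e_0/2$. We claim that $M>m_0$ provided
\begin{equation}\label{test}
e_0\geq0.71\quad\text{and}\quad e_0^2>2c_0+\frac{s^2m_0^2}{s^2+c_0}.
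\end{equation}

To see this, suppose $M\leq m_0$. Since $\psi\geq s-m_\psi$, we have $Q(M^2)\geq Q(m_0^2)\geq\xi e_0$. Equation (\ref{three}) then gives $e=\sqrt E\geq e_0$ and $2c\leq2c_0+(2\xi-\zeta)(e-e_0)$. The middle expression of Eq.~(\ref{two}) increases with $c$ at a rate between $1$ and $2$. Hence $e^2<e_0^2+2e_0(e-e_0)\leq e^2$, a contradiction.

For comparison, we add the two zero-field sum rules of Refs.~\cite{dls,kls} and use the N\'eel-state energy bound and Ref.~\cite{kt}. For $s\geq1$ this gives
\[
M(0)^2\geq\tfrac12\left[X+s^2-\sqrt{3/2}\,(2\xi-\zeta)s\right]\approx s^2-0.364\,s .
\]
That bound allows a spin reduction of $0.18$ at large $s$, whereas Eq.~(\ref{sw}) fixes the reduction at $0.078$.

\begin{table}[h]
\caption{Simple cubic lattice. The bounds follow by substitution into the formulas of the text and are rounded down.}
\label{tab}
\begin{tabular}{c|ccc|cc}
\hline
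$s$ & $M(0)$, zero-field bound & $M(0)$, Eq.~(\ref{test}) & $M_R(0)$ & $T_N/J$, Eq.~(\ref{TN}) & $T_R/J$\\
\hline
$1$ & $\geq0.79$ & $\geq0.86$ & $0.923$ & $\geq2.26$ & $2.638$\\
$3/2$ & $\geq1.30$ & $\geq1.38$ & $1.422$ & $\geq4.57$ & $4.946$\\
$2$ & $\geq1.80$ & $\geq1.89$ & $1.922$ & $\geq7.54$ & $7.914$\\
$5/2$ & $\geq2.31$ & $\geq2.40$ & $2.422$ & $\geq11.16$ & $11.541$\\
\hline
\end{tabular}
\end{table}

The on-site results (\ref{real}) and (\ref{pn}) use neither translation invariance nor reflection positivity. They hold on any bipartite graph with couplings $J_{ij}\geq0$, including layered and chain-like materials.

Our results have three limitations. First, for $s=\frac12$ the lower bound in Eq.~(\ref{main}) is empty, although Eqs.~(\ref{two}), (\ref{sandwich}), and (\ref{three}) remain valid. Second, the upper bound diverges at $T_R$, so we obtain no upper bound on $T_N$ and no critical exponent. Third, the $T^2$ law is not proved for $T\to0$ at fixed spin. Some error term is to be expected in the lower bounds, since simulations give $T_N\approx0.946J$ for $s=\frac12$ \cite{numerics}, below $T_R=0.989J$.

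In summary, the magnon number on a site of the Heisenberg antiferromagnet has a log-concave distribution, and the geometric distribution assumed in the RPA is its extreme case. Combined with infrared bounds in the symmetry-broken state, this replaces the decoupling approximation by exact inequalities. They show that $M^2\geq M_R^2-1$ for all spins and all $T<T_R$, and that the RPA and spin-wave magnetizations are correct to $O(1/s)$ at temperatures up to the order of $Js$.

\end{document}
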